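\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.2cm,right=2.2cm,top=2.4cm,bottom=2.4cm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\Ob}{\overline{\Omega}}
\allowdisplaybreaks

\begin{document}
\title[A problem of Brezis and Merle]{The sharp threshold for boundary blow-up in the Liouville equation and a problem of Brezis and Merle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper deals with the Liouville equation
\[
\left\{\begin{aligned}
-\Delta u&=V(x)e^{u}&&\text{in }\Omega,\\
u&=0&&\text{on }\partial\Omega,
\end{aligned}\right.
\]
on a smooth bounded planar domain. Brezis and Merle asked in 1991 whether solutions of bounded volume are uniformly bounded when the coefficients $V\ge0$ converge uniformly. We show that the answer is negative in every domain, and we determine how much regularity makes it positive. There is no blow-up at a boundary point $z$ where the local $C^{0,1/2}$ seminorm of $V$ stays below $A_*V(z)^{5/4}$, with $A_*=2^{19/4}\sqrt{\pi}\,\Gamma(1/4)^{-2}$. This requires no bound on the volume. The constant is sharp: in the case of equality, a single coefficient can have an unbounded sequence of solutions.
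\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation and main results}
Our subject is the Dirichlet problem
\begin{equation}\label{P}
\left\{\begin{aligned}
-\Delta u&=V(x)e^{u}&&\text{in }\Omega,\\
u&=0&&\text{on }\partial\Omega,
\end{aligned}\right.
\end{equation}
where $\Omega\subset\R^2$ is a smooth bounded domain and $0\le V\in C(\Ob)$. Solutions are continuous on $\Ob$ and satisfy the equation in the sense of distributions, so they are nonnegative. The equation says that the metric $e^u|dx|^2$ has Gaussian curvature $V/2$. We call $\int_\Omega e^u$ the volume of $u$ and $\int_\Omega Ve^u$ its mass.

Let $u_k$ solve \eqref{P} with coefficient $V_k$. Brezis and Merle \cite{BM} proved that $(u_k)$ is bounded on compact subsets of $\Omega$ under either of the assumptions
\begin{equation}\label{BM1}
0\le V_k\le b\quad\text{and}\quad\int_\Omega e^{u_k}\,dx\le C,
\end{equation}
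\begin{equation}\label{BM2}
0<a\le V_k\le b.
\end{equation}
They showed by an example that \eqref{BM1} gives no bound up to the boundary, and they raised the following question \cite[Open problem 1]{BM}.

\smallskip
\noindent\textbf{Problem.} \emph{Assume \eqref{BM1}, and assume that $V_k\to V$ in $C(\Ob)$. Is $(u_k)$ bounded in $L^\infty(\Omega)$?}
\smallskip

In the interior, uniform convergence of the coefficients is enough for the quantization theorem of Li and Shafrir \cite{LS}. At the boundary, the known positive results assume more. Chen and Li \cite{CL93} used moving planes to bound the solutions near $\partial\Omega$ when $\nabla\log V_k$ is bounded; see also Ma and Wei \cite{MW}. The work closest to ours is that of Bahoura, who used Pohozaev identities around boundary blow-up points. He treated uniformly Lipschitz coefficients in \cite{Ba1}. In \cite{Ba2} he treated H\"older exponents larger than $1/2$, under explicit bounds on the mass that allow only a few bubbles. To our knowledge, the problem as posed has remained open, and so has the H\"older case with arbitrary mass.

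We settle both, following an idea of Cingolani, Yang and Zhao \cite{CYZ}. For a nearly critical Hartree equation, they keep the blow-up point away from the boundary without moving planes, by inserting sharp pointwise estimates into the local Pohozaev identity for translations. For \eqref{P}, this approach yields the optimal exponent and the optimal constant.

Some notation is needed for the statements. By \cite{CL91}, every solution of $-\Delta v=e^v$ in $\R^2$ with $\int e^v<\infty$ has the form
\begin{equation}\label{W}
e^{v(y)}=\lambda^{-2}W\Big(\frac{y-y_0}{\lambda}\Big),\qquad W(y):=\frac{8}{(1+|y|^2)^2},\qquad\lambda>0,\ y_0\in\R^2.
\end{equation}
We have $\int_{\R}W\,dy_1=4\pi(1+y_2^2)^{-3/2}$. Hence $\int_{\R^2}W=8\pi$, and
\begin{equation}\label{kappa}
\kappa:=\int_{\{y_2>0\}}\frac{W(y)}{\sqrt{2y_2}}\,dy=\sqrt2\,\pi\,\frac{\Gamma(\frac14)\Gamma(\frac54)}{\Gamma(\frac32)}=\sqrt{\frac\pi2}\;\Gamma(\tfrac14)^2.
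\end{equation}
The threshold constant is
\begin{equation}\label{Astar}
A_*:=\frac{2^{1/4}\,16\pi}{\kappa}=\frac{2^{19/4}\sqrt\pi}{\Gamma(\frac14)^2}=3.628\ldots
\end{equation}
For a set $E$ we put
\[
[V]_E:=\sup_{x,x'\in E,\ x\ne x'}\frac{|V(x)-V(x')|}{|x-x'|^{1/2}},\qquad [V]_{z,r}:=[V]_{\Ob\cap B(z,r)}.
\]

The main result is a local estimate that involves neither the volume nor the mass.

\begin{thm}\label{T1}
Let $z\in\partial\Omega$, $r>0$, $0<a\le b$ and $0\le A<A_*a^{5/4}$. There are $r_0,C>0$, depending only on these data and on $\Omega$, with the following property. Suppose that
\[
a\le V(z)\le b,\qquad [V]_{z,r}\le A,
\]
and that $0\le u\in C(\Ob\cap B(z,r))$ solves $-\Delta u=Ve^u$ in $\Omega\cap B(z,r)$ and vanishes on $\partial\Omega\cap B(z,r)$. Then $u\le C$ in $\Omega\cap B(z,r_0)$.
\end{thm}

In the setting of Brezis and Merle this gives the following statement.

\begin{thm}\label{T2}
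Let $u_k$ solve \eqref{P} with coefficients $V_k\ge0$, where $V_k\to V$ in $C(\Ob)$. Assume that
\begin{equation}\label{cond}
\lim_{r\to0}\ \limsup_{k\to\infty}\ [V_k]_{z,r}<A_*V(z)^{5/4}\quad\text{at every }z\in\partial\Omega\text{ with }V(z)>0.
\end{equation}
Then $(u_k)$ is bounded in $L^\infty(\Omega)$ in each of the following cases:
\begin{itemize}
\item[$(a)$] the volumes $\int_\Omega e^{u_k}\,dx$ are bounded;
\item[$(b)$] $V>0$ on $\Ob$.
\end{itemize}
\end{thm}

Condition \eqref{cond} holds, for instance, if $(V_k)$ is bounded in $C^{0,\alpha}(\Ob)$ for some $\alpha>1/2$.

The next two theorems show that the strict inequality cannot be relaxed. In both, $V_0\in C^\infty(\Ob)$ is any positive coefficient for which \eqref{P} has a solution $u_0$. By the implicit function theorem, every small positive constant is such a coefficient.

\begin{thm}\label{T3}
Let $z\in\partial\Omega$. There are positive $V_k\in C^\infty(\Ob)$, corresponding solutions $u_k$ of \eqref{P}, and points $\xi_k\to z$ such that:
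\begin{itemize}
\item[$(a)$] $V_k\to V_0$ in $C^{0,\alpha}(\Ob)$ for all $\alpha<1/2$, and $[V_k-V_0]_{\Ob}\to A_*V_0(z)^{5/4}$;
\item[$(b)$] $V_ke^{u_k}\rightharpoonup V_0e^{u_0}+8\pi\delta_z$ as measures on $\Ob$, so the volumes are bounded;
\item[$(c)$] $u_k(\xi_k)+4\log\operatorname{dist}(\xi_k,\partial\Omega)\to2\log\big(2/V_0(z)\big)$.
\end{itemize}
In particular, the problem of Brezis and Merle has a negative answer in every smooth bounded domain.
\end{thm}

Compactness can fail even when the coefficient does not vary.

\begin{thm}\label{T4}
Let $z\in\partial\Omega$. Every neighborhood of $V_0$ in $C(\Ob)$ contains a positive function $V\in C^{0,1/2}(\Ob)\cap C^{0,3/4}_{\rm loc}(\Ob\setminus\{z\})$ with
\[
\lim_{r\to0}\,[V]_{z,r}=A_*V(z)^{5/4}
\]
for which \eqref{P} has both
\begin{itemize}
\item[$(a)$] a sequence of solutions with bounded volumes that is unbounded in $L^\infty(\Omega)$, and
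\item[$(b)$] a sequence of solutions whose volumes tend to infinity.
\end{itemize}
\end{thm}

A heuristic computation explains the exponent. A bubble at distance $d$ from the boundary has width $\mu\ge(1-o(1))\sqrt{2V}d^2$. It contributes $16\pi/d$ to the boundary side of the Pohozaev identity. A coefficient with $C^{0,1/2}$ seminorm $A$ contributes at most $\kappa A/(V\sqrt\mu)$ to the other side. In \cite{CYZ} one side of the identity is of lower order than the other. Here both are of order $1/d$, so their constants must be compared. Moreover, the number of bubbles is not bounded a priori. We therefore use one identity for all bubbles near $z$, and absorb every error in its boundary term.

\begin{Rem}
Several ingredients come from earlier work. Pohozaev identities were used against boundary blow-up, besides \cite{Ba1,Ba2,CYZ}, by Robert and Wei \cite{RW} and by Choi and Kim \cite{CK}. Lemma \ref{L1} is a boundary version, with sharp constant, of the $\sup+\inf$ inequality \cite{Sh,BLS,CLin}. Its derivation from Suzuki's mean value inequality follows Shafrir \cite{Sh}. In the examples we prescribe $Ve^u$ first and read off $V$ afterwards, as in \cite{BM}. The approximate solution is the usual one from \cite{dPKM,EGP}, with an added corrector.
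\end{Rem}

\subsection{Structure of the paper}
Section \ref{S2} gives pointwise estimates near a flat boundary. In Section \ref{S3} they are combined with a local Pohozaev identity to bound the normal derivative in $L^2$. Theorems \ref{T1} and \ref{T2} follow in Section \ref{S4}. In Section \ref{S5} we derive Theorems \ref{T3} and \ref{T4} from Proposition \ref{add}, which is proved in Section \ref{S6}. The appendix records the known results that we use.

\subsection{Notations}
We write $B_s=B(0,s)$ and $B_s^+=B_s\cap\{x_2>0\}$. The letters $c,C$ stand for positive constants that may change from line to line, and a subscript indicates an additional dependence. We write $[\varphi]$ for $[\varphi]_{\R^2}$. The Green function of $\Omega$ is $G(x,\xi)=-\frac1{2\pi}\log|x-\xi|+H(x,\xi)$.

\section{Pointwise estimates of solutions near a flat boundary}\label{S2}
In this section and the next we assume that $0<r\le1$ and
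\begin{equation}\label{H}
\left\{\begin{aligned}
&0<a\le V\le b\ \text{ in }\R^2,\qquad [V]\le A,\qquad 0\le u\in C^2(\overline{B_r^+}),\\
&-\Delta u=f:=Ve^u\ \text{ in }B_r^+,\qquad u=0\ \text{ on }\{x_2=0\}.
\end{aligned}\right.
\end{equation}
Constants depend only on $r,a,b,A$. Fix $\rho>0$ with $8\rho+2\sqrt{8\rho}\le r/2$. For $x\in B_{8\rho}^+$ let
\[
d=d(x):=x_2\le\tfrac1{16},\qquad m(x):=\inf_{B(x,d/2)}u.
\]

\begin{lem}\label{L1}
For $x\in B^+_{8\rho}$,
\begin{equation}\label{sharp}
V(x)\,d^2e^{u(x)/2}\le2+Cd^{1/4}\qquad\text{and}\qquad d^2e^{(u(x)+m(x))/2}\le C.
\end{equation}
In particular,
\begin{equation}\label{crude}
e^{u}\le Cd^{-4},\qquad m\le u\le C\log(1/d).
\end{equation}
\end{lem}

\begin{proof}
Identify $\R^2$ with $\mathbb C$. The map $\Phi(\zeta)=x+2id\zeta/(1-\zeta)$ sends the unit disc onto the upper half-plane, with $\Phi(0)=x$ and $|\Phi'(0)|=2d$. For $|\zeta|\le s_0:=1-\sqrt d$ we have $|\Phi(\zeta)-x|\le2\sqrt d\,|\zeta|$, so $\Phi(\zeta)\in B_r^+$. The function $v=u\circ\Phi+2\log|\Phi'|$ solves $-\Delta v=(V\circ\Phi)e^v$ in $B_{s_0}$. Let a bar denote the mean over $\partial B_s$, and put
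\[
Y(s)=e^{(v(0)-\bar v(s))/2}-1>0,\qquad q(s)=\frac{\inf_{B_s}V\circ\Phi}{\sup_{B_s}V\circ\Phi}\ge1-Cd^{1/4}\sqrt s.
\]
Lemma \ref{Suz}, with $K=\sup_{B_s}V\circ\Phi$, gives $K\int_{B_s}e^v\ge8\pi Y/(1+Y)$. Therefore
\[
sY'(s)=\frac{1+Y}{4\pi}\int_{B_s}(V\circ\Phi)e^v\ge2q(s)Y(s).
\]
As $s\to0$ we have $Y(s)/s^2\to V(x)e^{v(0)}/8=V(x)e^{u(x)}d^2/2$. Integration yields
\[
Y(s)\ge\tfrac12V(x)e^{u(x)}d^2s^2e^{-Cd^{1/4}}\qquad(0<s\le s_0).
\]
Since $\log|\Phi'|$ is harmonic, $v(0)-\bar v(s)=u(x)-\overline{u\circ\Phi}(s)$. Hence
\[
V(x)\,d^2\exp\Big(\tfrac12u(x)+\tfrac12\overline{u\circ\Phi}(s)\Big)\le2s^{-2}e^{Cd^{1/4}}.
\]
For the first inequality in \eqref{sharp}, take $s=s_0$ and use $u\ge0$. For the second, take $s=1/5$ and note that $\Phi(B_{1/5})\subset B(x,d/2)$.
\end{proof}

The function $m$ controls $u$ at the scale $d$, and it is in turn controlled by the normal derivative.

\begin{lem}\label{L2}
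There is $m_0>0$ such that the following hold for $x\in B^+_{4\rho}$.
\begin{itemize}
\item[$(a)$] $\int_{B(x,3d/4)}f\le Cm(x)$.
\item[$(b)$] $\displaystyle|\nabla u(x)|\le\frac{Cm(x)}{d}+C\int_{B(x,d/4)}\frac{f(y)}{|x-y|}\,dy$.
\item[$(c)$] If $m(x)\le m_0$, then $u\le Cm(x)$ in $B(x,d/3)$.
\item[$(d)$] $\partial_2u(t,0)\ge c\,m(x)/d$ whenever $|t-x_1|\le d$.
\end{itemize}
Consequently, in $B_{4\rho}^+$,
\begin{equation}\label{em}
e^u-1\le Ce^um,\qquad u\le Cm\log(1/d).
\end{equation}
\end{lem}

\begin{proof}
Let $D=B(x,3d/4)$. Since $u\ge0$, it dominates the Green potential of $f$ in $B(x,d)$. The Green function of this disc is at least $c$ on $D\times D$, which proves $(a)$.

Write $u=h+w$ in $D$, where $w\ge0$ is the Green potential of $f$ in $D$ and $h\ge0$ is harmonic. Harnack's inequality gives $h\le Cm(x)$ in $B(x,d/2)$, and so $|\nabla h(x)|\le Cm(x)/d$. Also $|\nabla w(x)|\le C\int_Df(y)|x-y|^{-1}dy$. Together with $(a)$, this proves $(b)$.

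Choose $m_0$ so small that $m(x)\le m_0$ implies $\int_Df\le\pi$. In that case $\int_De^{2w}\le Cd^2$ by Lemma \ref{BMl}, and hence $\|f\|_{L^2(B(x,d/2))}\le Cd$. Split the Green potential into the parts over $B(x,d/2)$ and its complement in $D$. The Cauchy--Schwarz inequality and $(a)$ give $w\le Cd^2+Cm(x)$ in $B(x,d/3)$. Since $f\ge a$, part $(a)$ also gives $d^2\le Cm(x)$. This proves $(c)$.

Let $h_0$ be harmonic in $B_2^+\setminus\overline{B((0,1),1/2)}$, equal to $1$ on the small circle and to $0$ on $\partial B_2^+$. By Hopf's lemma, $\partial_2h_0(t,0)\ge c$ for $|t|\le1$. The maximum principle gives $u((x_1,0)+dy)\ge m(x)h_0(y)$, and $(d)$ follows.

Finally, $(c)$ implies $\min\{u,1\}\le Cm$. With \eqref{crude}, this gives \eqref{em}.
\end{proof}

We next describe the points where the first bound in \eqref{sharp} is attained up to a fixed factor. Let $0<\ep<\min\{1,a/2\}$ and $R=1/\ep$. For $\xi\in B_{3\rho}^+$ put $\mu=\mu_\xi:=(8/f(\xi))^{1/2}$. By \eqref{sharp},
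\begin{equation}\label{mu}
\mu_\xi\ge\frac{\sqrt{2V(\xi)}\,d(\xi)^2}{1+Cd(\xi)^{1/4}}.
\end{equation}
We call $\xi$ an \emph{$\ep$-peak} if it has the following three properties:
\begin{itemize}
\item[(P1)] $4R\mu\le d(\xi)^{3/2}$;
\item[(P2)] $\xi$ is a critical point of $u$, and it is the only one in $B(\xi,4R\mu)$;
\item[(P3)] $\|8e^{u(\xi+\mu\,\cdot)-u(\xi)}-W\|_{C^1(B_{4R})}\le\ep^4$.
\end{itemize}
For distinct $\ep$-peaks the discs $B(\xi,2R\mu_\xi)$ are disjoint. Otherwise (P2) would fail for the peak with the larger $\mu$.

\begin{lem}\label{L3}
There is $\delta=\delta(\ep,r,a,b,A)>0$ such that every $x\in B_{2\rho}^+$ with $d\le\delta$ and $d^2e^{u(x)/2}\ge\ep$ belongs to $B(\xi,R\mu_\xi)$ for some $\ep$-peak $\xi$.
\end{lem}

\begin{proof}
Suppose not. Then there are $V_k,u_k$ as in \eqref{H}, and points $x_k$ with $d_k=d(x_k)\to0$, for which the assertion fails. The functions
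\[
v_k(y)=u_k(x_k+d_k^2y)+4\log d_k
\]
solve $-\Delta v_k=V_k(x_k+d_k^2y)e^{v_k}$. They are locally bounded above by \eqref{sharp}, and $v_k(0)\ge2\log\ep$. By the Harnack and Schauder estimates, a subsequence converges in $C^2_{\rm loc}(\R^2)$ to a solution of $-\Delta v=V_\infty e^v$, where $V_\infty\in[a,b]$ is a constant.

The second inequality in \eqref{sharp} gives $m(x_k)\le C_\ep$. Hence $\int e^v<\infty$ by Lemma \ref{L2}$(a)$, and \eqref{W} shows that $V_\infty e^v=\lambda^{-2}W((y-y_0)/\lambda)$. The first inequality in \eqref{sharp} gives
\[
1+\frac{|y_0|^2}{\lambda^2}=e^{(v(y_0)-v(0))/2}\le\frac{2}{a\ep}<R^2.
\]
The only critical point of $v$ is its nondegenerate maximum $y_0$. Thus $v_k$ has a critical point $y_k\to y_0$, which for large $k$ is its only one in $B(y_0,5R\lambda)$. Put $\xi_k=x_k+d_k^2y_k$, so that $\mu_{\xi_k}/d_k^2\to\lambda$. For large $k$, the point $\xi_k$ is an $\ep$-peak of $u_k$ and $|x_k-\xi_k|<R\mu_{\xi_k}$. This is a contradiction.
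\end{proof}

\section{An estimate for the normal derivative}\label{S3}
This section proves the following bound, which is the core of Theorem \ref{T1}.

\begin{thm}\label{T5}
Assume \eqref{H} and $\ell:=A/(A_*a^{5/4})<1$. Then $\int_{-\rho}^{\rho}\partial_2u(t,0)^2\,dt\le C$.
\end{thm}

\subsection{The local Pohozaev identity}
Fix $\eta\in C_c^\infty(B_{2\rho})$ with $0\le\eta\le1$ and $\eta=1$ on $B_\rho$, and let $\chi=\eta^{20}$. Considering separately the cases $\eta(x)\ge\sqrt d$ and $\eta(x)<\sqrt d$, we find for $x\in B_{8\rho}^+$ that
\begin{equation}\label{chi1}
|\nabla\chi(x)|\le C\eta(x)^{19}\le C\big(d^{-1/2}\chi(x)+d^9\big).
\end{equation}
If $|x'-x|\le Ld$, then $|\chi(x')-\chi(x)|\le C_Ld\,(\eta(x)+d)^{19}$. Therefore
\begin{equation}\label{chi2}
|\chi(x')-\chi(x)|\le C_L\big(d^{1/2}\chi(x)+d^{10}\big)\qquad\text{for }|x'-x|\le Ld.
\end{equation}
Integrals in $x$ with no indicated domain are taken over $B_{4\rho}^+$. Define
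\[
\mathcal B=\int_{-2\rho}^{2\rho}\chi(t,0)\,\partial_2u(t,0)^2\,dt,\qquad
\mathcal I=\int\frac{\chi e^um}{d}\,dx,\qquad
\mathcal J=\int\frac{\chi e^um}{d^{3/4}}\,dx.
\]
These are finite, because $m\le u$ and $u$ is a Lipschitz function vanishing on $\{x_2=0\}$. By \eqref{crude},
\begin{equation}\label{J}
\mathcal J\le\delta^{1/4}\mathcal I+C_\delta\qquad\text{for every }\delta>0.
\end{equation}

\begin{lem}\label{L4}
Let $g=\chi(e^u-1)$. Then
\[
\tfrac12\mathcal B\le\int V\partial_2g\,dx+C\mathcal J+C.
\]
\end{lem}

\begin{proof}
Multiplying the equation by $\chi\partial_2u$ and integrating by parts, we obtain
\begin{equation}\label{Poh}
\tfrac12\mathcal B=\int\chi V\partial_2(e^u)\,dx-\int\Big(\partial_2u\,\nabla u\cdot\nabla\chi-\tfrac12|\nabla u|^2\partial_2\chi\Big)dx.
\end{equation}
Hence
\[
\tfrac12\mathcal B\le\int V\partial_2g\,dx+C\int\eta^{19}\big(e^u-1+|\nabla u|^2\big)dx.
\]
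Testing the equation with $\eta^{19}u$ gives
\[
\int\eta^{19}|\nabla u|^2dx=\int\eta^{19}fu\,dx+\tfrac12\int u^2\Delta(\eta^{19})\,dx.
\]
The last integral is bounded, by \eqref{crude}. By \eqref{em}, \eqref{chi1} and \eqref{crude},
\[
\int\eta^{19}(e^u-1+fu)\,dx\le C\int\big(d^{-1/2}\chi+d^9\big)e^um\log(1/d)\,dx\le C\mathcal J+C.\qedhere
\]
\end{proof}

\subsection{Sharp estimates of the two sides}
Let $\ep>0$ be small and $R=1/\ep$. Fix $\delta=\delta(\ep)\le\ep^8$ so small that Lemma \ref{L3} applies and that \eqref{chi2} gives
\begin{equation}\label{chi3}
|\chi(x')-\chi(\xi)|\le\ep^4\chi(\xi)+C_\ep d(\xi)^{10}\qquad\text{if }d(\xi)\le2\delta\text{ and }|x'-\xi|\le2Rd(\xi).
\end{equation}
Constants without a subscript do not depend on $\ep$.

Let $\Xi$ be the set of $\ep$-peaks $\xi$ with $d(\xi)\le2\delta$. It is finite, since $u$ is bounded and the discs $B(\xi,2R\mu_\xi)$ are disjoint. Disjointness and \eqref{mu} also give
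\begin{equation}\label{sum}
\sum_{\xi\in\Xi}d(\xi)^4\le C\sum_{\xi\in\Xi}\mu_\xi^2\le C.
\end{equation}
We compare both sides of the Pohozaev identity with the sum
\[
\mathcal S:=\sum_{\xi\in\Xi}\frac{\chi(\xi)}{d(\xi)}.
\]

\begin{lem}\label{L5}
We have $\mathcal I\le C\mathcal B+C$ and $(32\pi-C\ep)\mathcal S\le\mathcal B+C_\ep$.
\end{lem}

\begin{proof}
The function $u$ dominates the Green potential of $f$ in $B_r^+$, and both vanish on the diameter. Thus
\begin{equation}\label{Poi}
\partial_2u(t,0)\ge\int_{B_r^+}P(x,t)f(x)\,dx,\qquad P(x,t)=\frac{x_2}{\pi}\Big(\frac1{|x-t|^2}-\frac{r^2}{|r^2-tx|^2}\Big).
\end{equation}
Here $P\ge0$ is the Poisson kernel of the half-disc, written in complex notation. For $|x|,|t|\le r/2$,
\begin{equation}\label{Poi2}
P(x,t)\ge\frac{x_2}{\pi|x-t|^2}\Big(1-\frac{2|x-t|^2}{r^2}\Big).
\end{equation}

\textbf{Estimate of $\mathcal I$.} Let $x\in B_{2\rho}^+$ and $|t-x_1|\le d$. Then $P(x,t)\ge c/d$. Also $\chi(t,0)\ge\frac12\chi(x)-Cd^{10}$; this follows from \eqref{chi2} for small $d$, and is trivial otherwise. By \eqref{Poi}, Lemma \ref{L2}$(d)$ and \eqref{crude},
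\[
\mathcal B\ge\int_{B_{2\rho}^+}f(x)\int_{|t-x_1|\le d}\chi(t,0)P(x,t)\,\partial_2u(t,0)\,dt\,dx\ge c\,\mathcal I-C.
\]

\textbf{Estimate of $\mathcal S$.} Let $\xi\in\Xi$ and $d=d(\xi)$. By (P1), (P3) and the bound $[V]\le A$, we have $\int_{B(\xi,R\mu)}f\ge8\pi-C\ep$. Then (P1) and \eqref{Poi2} give
\[
p_\xi(t):=\int_{B(\xi,R\mu)}P(x,t)f(x)\,dx\ge\frac{(8-C\ep)\,d}{(t-\xi_1)^2+d^2}\qquad\text{for }|t-\xi_1|\le Rd.
\]
The discs are disjoint and $p_\xi\ge0$, so $\partial_2u(t,0)^2\ge\sum_\xi p_\xi(t)^2$. Using \eqref{chi3} and $\int_{-R}^R(1+s^2)^{-2}ds\ge\frac\pi2-\ep$, we get
\[
\mathcal B\ge\sum_{\xi\in\Xi}\Big((32\pi-C\ep)\frac{\chi(\xi)}{d(\xi)}-C_\ep d(\xi)^9\Big).
\]
Now apply \eqref{sum}.
\end{proof}

Fix a radial nonincreasing $\theta\in C_c^\infty(B_2)$ with $\theta=1$ on $B_1$. Put
\[
\theta_\xi(x)=\theta\Big(\frac{x-\xi}{R\mu_\xi}\Big),\qquad\Theta=\sum_{\xi\in\Xi}\theta_\xi,\qquad g_0=(1-\Theta)g.
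\]

\begin{lem}\label{L6}
We have $\int V\partial_2(\Theta g)\,dx\le(16\pi\ell+C\ep)\mathcal S+C_\ep$.
\end{lem}

\begin{proof}
Fix $\xi\in\Xi$, write $d=d(\xi)$, and let
\[
\phi(y)=\frac{V(\xi+\mu y)-V(\xi)}{\sqrt\mu},\qquad w(y)=\theta(y/R)W(y).
\]
Then $[\phi]\le A$ and $\phi(0)=0$. By the definition of $\mu$,
\[
\mu^2V(\xi)\,g(\xi+\mu y)=\chi(\xi+\mu y)\big(8e^{u(\xi+\mu y)-u(\xi)}-\mu^2V(\xi)\big).
\]
By (P1), (P3), \eqref{chi1} and \eqref{chi3}, this function differs from $\chi(\xi)W$ by at most $C\ep^4\chi(\xi)+C_\ep d^{10}$ in $C^1(B_{2R})$. Since $\int\partial_2(\theta_\xi g)\,dx=0$ and $\int_{B_{2R}}|\phi|\le CR^{5/2}$, a change of variables gives
\begin{equation}\label{one}
\int V\partial_2(\theta_\xi g)\,dx\le\frac{1}{V(\xi)\sqrt\mu}\Big(\chi(\xi)\int_{\R^2}\phi\,\partial_2w\,dy+C\ep\chi(\xi)+C_\ep d^{10}\Big).
\end{equation}
The function $w$ is even in $y_2$ and nonincreasing in $|y_2|$. Therefore
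\begin{align*}
\int_{\R^2}\phi\,\partial_2w\,dy&=\int_{\{y_2>0\}}\big(\phi(y_1,y_2)-\phi(y_1,-y_2)\big)\partial_2w\,dy\\
&\le A\int_{\{y_2>0\}}\sqrt{2y_2}\,(-\partial_2w)\,dy=A\int_{\{y_2>0\}}\frac{w}{\sqrt{2y_2}}\,dy\le\kappa A.
\end{align*}
By \eqref{mu} and \eqref{Astar},
\[
\frac1{V(\xi)\sqrt\mu}\le\frac{1+C\ep}{2^{1/4}a^{5/4}\,d},\qquad\frac{\kappa A}{2^{1/4}a^{5/4}}=16\pi\ell.
\]
Insert these bounds into \eqref{one}, sum over $\xi$, and use \eqref{sum}.
\end{proof}

\begin{lem}\label{L7}
We have $\big|\int V\partial_2g_0\,dx\big|\le C\sqrt\ep\,\mathcal I+C_\ep$.
\end{lem}

\begin{proof}
Let $V_s$ be the standard mollification of $V$ at scale $s$. Then $|V-V_s|\le A\sqrt s$ and $|\nabla V_s|+|\partial_sV_s|\le C/\sqrt s$. Define $\widetilde V(x)=V_s(x)$ with $s=d(x)^2/\ep$. This function satisfies
\[
|V-\widetilde V|\le\frac{Cd}{\sqrt\ep},\qquad|\partial_2\widetilde V|\le C\Big(\frac{\sqrt\ep}{d}+\frac1{\sqrt\ep}\Big).
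\]
Write $V=\widetilde V+(V-\widetilde V)$ and integrate by parts in the first term. There is no boundary term, because $g_0=0$ on $\{x_2=0\}$. Since $0\le g_0\le C\chi e^um$ by \eqref{em},
\begin{equation}\label{dual}
\Big|\int V\partial_2g_0\,dx\Big|\le C\sqrt\ep\,\mathcal I+\frac{C}{\sqrt\ep}\Big(\mathcal J+\int d\,|\nabla g_0|\,dx\Big).
\end{equation}
The last integral is at most $I_1+I_2$, where
\[
I_1=\int d\,\big(|\nabla\chi|+\chi|\nabla\Theta|\big)(e^u-1)\,dx,\qquad I_2=\int d\,(1-\Theta)\chi e^u|\nabla u|\,dx.
\]

\textbf{Estimate of $I_1$.} By (P1) and \eqref{mu}, $|\nabla\Theta|\le C\ep d^{-2}$. Hence \eqref{em}, \eqref{chi1} and \eqref{crude} give $I_1\le C\ep\mathcal I+C\mathcal J+C$.

\textbf{Estimate of $I_2$.} By \eqref{crude} and Lemma \ref{L2}$(b)$, the region $\{d>\delta\}$ contributes at most $C_\ep$. Let
\[
E=\{x\in B_{2\rho}^+:\ d\le\delta,\ \Theta(x)<1\}.
\]
Lemma \ref{L3} and (P1) show that $e^u\le\ep^2d^{-4}$ on $E$. Note that $|x-y|<d(x)/4$ implies $|x-y|<d(y)/3$. So Lemma \ref{L2}$(b)$, Fubini's theorem and \eqref{chi2} give
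\begin{equation}\label{I2}
I_2\le C_\ep+C\mathcal J+C\int_{B_{3\rho}^+}\big(\chi(y)+d(y)^{10}\big)\,d(y)f(y)K(y)\,dy,
\end{equation}
where
\[
K(y)=\int_{E\cap B(y,d(y)/3)}\frac{e^{u(x)}}{|x-y|}\,dx.
\]
If $m(y)\le m_0$, then $f(y)$ and $K(y)$ are bounded, by Lemma \ref{L2}$(c)$. If $m(y)>m_0$, we use the elementary inequality $\int_{\R^2}|h(x)|\,|x-y|^{-1}dx\le C\|h\|_\infty^{1/2}\|h\|_1^{1/2}$ together with Lemma \ref{L2}$(a)$. This gives
\[
K(y)\le C\ep\,d(y)^{-2}m(y)^{1/2}\le C\ep\,d(y)^{-2}m(y).
\]
By \eqref{I2} and \eqref{crude}, it follows that $I_2\le C\ep\mathcal I+C\mathcal J+C_\ep$.

Finally, $\mathcal J\le\ep^2\mathcal I+C_\ep$ by \eqref{J}. The lemma now follows from \eqref{dual}.
\end{proof}

\subsection{Proof of Theorem \ref{T5}}
\begin{proof}[Proof of Theorem \ref{T5}]
Lemmas \ref{L4}, \ref{L6}, \ref{L7} and \eqref{J} give
\[
\tfrac12\mathcal B\le(16\pi\ell+C\ep)\mathcal S+C\sqrt\ep\,\mathcal I+C_\ep.
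\]
By Lemma \ref{L5}, this implies $\mathcal B\le(\ell+C\sqrt\ep)\mathcal B+C_\ep$. Since $\ell<1$, we can fix $\ep$ with $\ell+C\sqrt\ep<1$. As $\mathcal B$ is finite, we obtain $\mathcal B\le C$. The theorem follows because $\chi=1$ on $B_\rho$.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S4}
We first flatten the boundary. Given $z\in\partial\Omega$, take a smooth simply connected subdomain that coincides with $\Omega$ near $z$. Its Riemann map is smooth up to the boundary, with nonvanishing derivative \cite[Chapter 3]{Po}. So there is a conformal diffeomorphism $F$ from a closed half-disc onto a neighborhood of $z$ in $\Ob$, mapping the diameter into $\partial\Omega$, with $F(0)=z$ and $|F'(0)|=1$. The function $u\circ F$ solves the same equation as $u$, with coefficient $\widehat V=|F'|^2\,V\circ F$.

\subsection{Proof of Theorem \ref{T1}}
\begin{proof}[Proof of Theorem \ref{T1}]
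On $B_{r'}^+$ we have
\[
a-o(1)\le\widehat V\le b+o(1),\qquad[\widehat V]_{B_{r'}^+}\le A+o(1)\qquad\text{as }r'\to0,
\]
uniformly in $V$. The function $\widehat V$ extends to $\R^2$ with the same bounds and the same seminorm, by McShane's extension followed by truncation. By Schauder theory, $u\circ F$ is $C^2$ up to the diameter. After a small change of $a,b,A$ that preserves $A<A_*a^{5/4}$, we may therefore assume the hypotheses of Theorem \ref{T5}.

Let $s\le\rho/2$. By \eqref{Poi2}, $\int_{|t-x_1|\le d}P(x,t)\,dt\ge c$ for $x\in B_s^+$. Hence \eqref{Poi} and Theorem \ref{T5} give
\[
\int_{B_s^+}f\,dx\le C\int_{-2s}^{2s}\partial_2u(t,0)\,dt\le C\sqrt s.
\]
Fix $s$ so that the right-hand side is at most $\pi$. By \eqref{crude}, $\int_{B_s^+}u\le C$. Lemma \ref{small} now gives $u\le C$ in $B_{s/4}^+$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
\begin{proof}[Proof of Theorem \ref{T2}]
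For large $k$, either \eqref{BM1} or \eqref{BM2} holds. So $(u_k)$ is bounded on compact subsets of $\Omega$ by \cite{BM}. It remains to bound $u_k$, for large $k$, near each point $z\in\partial\Omega$.

Suppose that $V(z)>0$. By \eqref{cond}, there are $r>0$, $a\in(0,V(z))$ and $A<A_*a^{5/4}$ such that $[V_k]_{z,r}\le A$ for large $k$. Then Theorem \ref{T1} applies.

Suppose that $V(z)=0$, so that we are in case $(a)$. The volumes are bounded and $V_k\to V$ uniformly. Hence the mass of $u_k$ in some fixed neighborhood of $z$ is at most $\pi$ for large $k$. Also $\int_\Omega u_k\le\int_\Omega e^{u_k}\le C$. Lemma \ref{small}, applied to $u_k\circ F$, gives the bound.
\end{proof}

\section{Proof of Theorems \ref{T3} and \ref{T4}}\label{S5}
From now on $d=d(\xi)=\operatorname{dist}(\xi,\partial\Omega)$. Both theorems rest on the next proposition, which adds one bubble to a given solution. Its proof is given in Section \ref{S6}.

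\begin{Prop}\label{add}
Let $u_0$ solve \eqref{P} with a positive coefficient $V_0\in C^\infty(\Ob)$. Let $z\in\partial\Omega$ and $\sigma>0$. For $\xi\in\Omega$ close to $z$ there are $\beta_\xi\in C_c^\infty(B(\xi,d/4))$, $\gamma_\xi\in C^\infty(\Ob)$ and a solution $u_\xi$ of \eqref{P} with coefficient
\[
V_\xi=V_0\,e^{\beta_\xi+\gamma_\xi}
\]
such that, as $\xi\to z$:
\begin{itemize}
\item[$(a)$] $\|\beta_\xi\|_\infty=O(d)$, $\ \limsup\,[\beta_\xi]\le A_*V_0(z)^{1/4}+\sigma$, and $\gamma_\xi\to0$ in $C^{0,3/4}(\Ob)$;
\item[$(b)$] $V_\xi e^{u_\xi}\rightharpoonup V_0e^{u_0}+8\pi\delta_z$ as measures on $\Ob$;
\item[$(c)$] $u_\xi(\xi)+4\log d\to2\log(2/V_0(z))$.
\end{itemize}
\end{Prop}

\subsection{Proof of Theorem \ref{T3}}
\begin{proof}[Proof of Theorem \ref{T3}]
Apply Proposition \ref{add} with $\sigma=1/k$, and choose $\xi_k$ close enough to $z$. This gives coefficients $V_k=V_0e^{\beta_k+\gamma_k}$ and solutions $u_k$ that satisfy $(b)$ and $(c)$, with
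\[
\|\beta_k\|_\infty+\|\gamma_k\|_{C^{0,3/4}}\to0,\qquad\limsup_{k\to\infty}\,[\beta_k]\le A_*V_0(z)^{1/4}.
\]
The supports of $\beta_k$ shrink to $z$. Hence each term on the right-hand side of
\[
V_k-V_0-V_0(z)\beta_k=V_0e^{\beta_k}(e^{\gamma_k}-1)+V_0(e^{\beta_k}-1-\beta_k)+(V_0-V_0(z))\beta_k
\]
tends to zero in $C^{0,1/2}(\Ob)$. It follows that $\limsup\,[V_k-V_0]_{\Ob}\le A_*V_0(z)^{5/4}$. By interpolation, $V_k\to V_0$ in $C^{0,\alpha}(\Ob)$ for $\alpha<1/2$.

Suppose that the lower limit of $[V_k-V_0]_{\Ob}$ were smaller than $A_*V_0(z)^{5/4}$. Since $[V_0]_{z,r}\to0$ as $r\to0$, Theorem \ref{T1} would bound a subsequence of $(u_k)$ near $z$. This contradicts $(c)$, and $(a)$ is proved.
\end{proof}

\subsection{Proof of Theorem \ref{T4}}
Call a solution $u$ with coefficient $V$ \emph{nondegenerate} if $-\Delta-Ve^u$ has trivial Dirichlet kernel. We use two observations.

First, a nondegenerate solution persists, and varies continuously in $C(\Ob)$, under small perturbations of $V$ in $C(\Ob)$. This is the implicit function theorem for the map $(V,u)\mapsto u-(-\Delta)^{-1}(Ve^u)$.

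Second, if $V$ is smooth and positive, a solution $u$ can be made nondegenerate by an arbitrarily small smooth change of the pair $(V,u)$. Indeed, $tu$ solves \eqref{P} with coefficient $tVe^{(1-t)u}$. Its linearized operator $-\Delta-tVe^u$ has a kernel only for a discrete set of values of $t$.

\begin{proof}[Proof of Theorem \ref{T4}]
We construct smooth positive coefficients $V_j$ and nondegenerate solutions $u_j$, whose masses we call $M_j$. Once $(V_j,u_j)$ is chosen, we select a closed ball $\mathcal N_j\subset C(\Ob)$ centered at $V_j$, contained in $\mathcal N_{j-1}$ if $j\ge2$. We take it so small that every $V\in\mathcal N_j$ has a solution $S_j(V)$ with
\begin{equation}\label{pers}
\|S_j(V)-u_j\|_\infty\le1,\qquad\Big|\int_\Omega Ve^{S_j(V)}dx-M_j\Big|\le1.
\end{equation}

Start with a nondegenerate pair $(V_1,u_1)$ close to $(V_0,u_0)$. We may assume that $\mathcal N_1$ lies in the given neighborhood of $V_0$ and consists of positive functions.

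For $j\ge2$, let $i=1$ if $j$ is even and $i=j-2$ if $j$ is odd. Apply Proposition \ref{add} to the pair $(V_{j-1},S_i(V_{j-1}))$, with $\sigma=1/(2j)$, at a point $\xi_j$ very close to $z$. Then make the new solution nondegenerate. Writing $d_j=d(\xi_j)$, we obtain in this way $V_j=V_{j-1}e^{\beta_j+\gamma_j}$ in the interior of $\mathcal N_{j-1}$, and a solution $u_j$, such that
\begin{gather}
\max u_j\ge j,\qquad|M_j-M_i-8\pi|\le2,\label{ind1}\\
|\xi_j-z|\le1/j,\qquad d_j\le d_{j-1}/4\ \ (\text{with }d_1:=1),\qquad\operatorname{supp}\beta_j\subset B(\xi_j,d_j/4),\notag\\
\|\gamma_j\|_{C^{0,3/4}}\le2^{-j},\qquad\|\beta_j\|_\infty\le2^{-j}\sqrt{d_j},\qquad[\beta_j]\le A_*V_{j-1}(z)^{1/4}+1/j.\notag
\end{gather}
The $V_j$ converge uniformly to $V=V_1e^{\beta+\gamma}$, where $\beta=\sum_{j\ge2}\beta_j$ and $\gamma=\sum_{j\ge2}\gamma_j\in C^{0,3/4}(\Ob)$. This limit belongs to every $\mathcal N_j$. Since $V$ is positive and continuous, mass and volume are comparable. By \eqref{pers} and \eqref{ind1}, the solutions $S_j(V)$ with $j$ even give $(a)$, and those with $j$ odd give $(b)$.

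It remains to estimate the seminorm. If $x\in\operatorname{supp}\beta_j$ and $x'\in\operatorname{supp}\beta_l$ with $j<l$, then $|x-x'|\ge d_j/4$. In this case
\[
|\beta(x)-\beta(x')|\le2^{2-j}|x-x'|^{1/2}.
\]
For any other pair of points, at most one $\beta_j$ contributes to $\beta(x)-\beta(x')$. The supports accumulate only at $z$, and a small disc centered at $z$ meets only supports of large index. Hence $V$ has the stated regularity, and
\[
\lim_{r\to0}\,[V]_{z,r}=V(z)\lim_{r\to0}\,[\beta]_{z,r}\le A_*V(z)^{5/4}.
\]
At every other boundary point the corresponding limit is zero. A strict inequality at $z$ would therefore contradict $(a)$, by Theorem \ref{T2} with $V_k=V$.
\end{proof}

\section{Proof of Proposition \ref{add}}\label{S6}
We begin with the profile of the perturbation and its corrector.

\begin{lem}\label{prof}
For every $\sigma'>0$ there are $\varphi\in C_c^\infty(\R^2)$ and $\psi\in C^\infty(\R^2)$ such that $[\varphi]\le8\pi/\kappa+\sigma'$ and
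\begin{equation}\label{psi}
-\Delta\psi=W\,(y_2+\varphi+\psi),\qquad|\psi|+(1+|y|)|\nabla\psi|\le C(1+|y|)^{-1/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $\varphi_*(y)=-\operatorname{sgn}(y_2)\sqrt{|y_2|/2}$. The inequality $\sqrt s+\sqrt t\le\sqrt{2(s+t)}$ gives $[\varphi_*]=1$. By \eqref{kappa}, $\int\varphi_*\partial_2W=\kappa$.

Put $T_M=(M-\sqrt{|y|})_+$. The function $\max\{-T_M,\min\{\varphi_*,T_M\}\}$ is odd in $y_2$, has compact support, and has seminorm at most $1$. Mollification with a radial kernel preserves these properties. Take $M$ large and the mollification scale small, and then multiply by a constant. By dominated convergence, we obtain $\varphi\in C_c^\infty(\R^2)$, odd in $y_2$, with
\[
[\varphi]\le\frac{8\pi}\kappa+\sigma',\qquad\int_{\R^2}\varphi\,\partial_2W\,dy=8\pi.
\]

Stereographic projection identifies $\frac12W|dy|^2$ with the round metric of $\mathbb S^2$. The equation in \eqref{psi} becomes
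\[
-\Delta_{\mathbb S^2}\psi-2\psi=2(y_2+\varphi),
\]
whose right-hand side belongs to $L^{4/3}(\mathbb S^2)$. The kernel of the operator is spanned by
\[
\frac{y_1}{1+|y|^2},\qquad\frac{1-|y|^2}{1+|y|^2},\qquad\frac{y_2}{1+|y|^2}=-\frac{\partial_2W}{4W}.
\]
The right-hand side is orthogonal to the first two functions by parity. It is orthogonal to the third because $\int(y_2+\varphi)\partial_2W\,dy=-8\pi+8\pi=0$.

Hence there is a solution $\psi\in W^{2,4/3}(\mathbb S^2)\subset C^{0,1/2}(\mathbb S^2)$, and we may take it odd in $y_2$. It then vanishes at the point at infinity, so $|\psi|\le C(1+|y|)^{-1/2}$. It is smooth on $\R^2$, and $|\Delta\psi|\le C(1+|y|)^{-3}$. Interior estimates on the discs $B(y,|y|/2)$ give the gradient bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{add}]
Fix $\varphi,\psi$ as in Lemma \ref{prof}. In this proof, constants may depend on $\Omega,V_0,u_0,\varphi,\psi$, but not on $\xi$.

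\textbf{Step 1: the construction.} Put $f_0=V_0e^{u_0}$, and define $\Lambda$, $\mu$ and $\tau$ by
\[
\Lambda(x)=\log f_0(x)+8\pi H(x,\xi),\qquad8\mu^2=e^{\Lambda(\xi)},\qquad\tau=\mu|\nabla\Lambda(\xi)|.
\]
By Lemma \ref{Green}, as $\xi\to z$,
\begin{equation}\label{par}
\mu=\big(\sqrt{2V_0(z)}+o(1)\big)d^2,\qquad\tau=(2+o(1))\frac\mu d=O(d).
\end{equation}
Let $s=|x-\xi|$ and $y=O_\xi(x-\xi)/\mu$, where the rotation $O_\xi$ is chosen so that $\nabla\Lambda(\xi)\cdot(x-\xi)=\tau y_2$. Below, $\varphi$ and $\psi$ are evaluated at $y$. Set
\[
w=8\pi H(x,\xi)-2\log(\mu^2+s^2)=8\pi G(x,\xi)-2\log\Big(1+\frac{\mu^2}{s^2}\Big),
\]
so that $-\Delta w=W_\mu:=\mu^{-2}W(y)$. Define the smooth positive function
\begin{equation}\label{f}
f=f_0\,e^{w+\tau(\varphi+\psi)}=W_\mu\,e^{\Lambda(x)-\Lambda(\xi)+\tau(\varphi+\psi)}.
\end{equation}
Let $u_\xi$ solve the linear problem $-\Delta u_\xi=f$ in $\Omega$, $u_\xi=0$ on $\partial\Omega$, and put $V_\xi=fe^{-u_\xi}$. Then $u_\xi$ solves \eqref{P} with coefficient $V_\xi=V_0e^{\beta_\xi+\gamma_\xi}$, where
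\[
\beta_\xi=\tau\varphi,\qquad\gamma_\xi=u_0+w+\tau\psi-u_\xi.
\]
By \eqref{par}, $\beta_\xi$ is supported in $B(\xi,d/4)$ for small $d$, and $\|\beta_\xi\|_\infty=O(d)$. Moreover,
\[
[\beta_\xi]=\frac{\tau}{\sqrt\mu}[\varphi]\longrightarrow2\,(2V_0(z))^{1/4}[\varphi].
\]
By \eqref{Astar}, this limit is at most $A_*V_0(z)^{1/4}+\sigma$ if $\sigma'$ is small.

\textbf{Step 2: the error in the equation.} By \eqref{psi},
\begin{equation}\label{E}
\Delta\gamma_\xi=\mathcal E:=f-f_0-W_\mu-\tau W_\mu(y_2+\varphi+\psi).
\end{equation}
Let $s\le d/2$. Lemma \ref{Green} gives $\Lambda(x)-\Lambda(\xi)=\tau y_2+O(s^2/d^2)$, and we have $|\tau y_2|\le Cs/d$. Expanding the second expression in \eqref{f}, we find
\[
|\mathcal E|\le C+CW_\mu\Big(\frac{s^2}{d^2}+d^2\Big)\le\frac{Cd^2}{(d^2+s)^2}.
\]
Let $s\ge d/2$. Lemma \ref{Green} gives $|w|+\tau|\varphi+\psi|\le Cd/s$, so $|f-f_0|\le Cd/s$ by the first expression in \eqref{f}. The other terms of $\mathcal E$ are $O(d^3/s^3)$. Thus, throughout $\Omega$,
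\[
|\mathcal E|\le\frac{Cd^2}{(d^2+s)^2}+\frac{Cd}{d+s}.
\]
This majorant is radially decreasing about $\xi$. By direct integration and the rearrangement inequality,
\begin{equation}\label{Eb}
\|\mathcal E\|_{L^1(\Omega)}\le Cd,\qquad\sup_{x\in\Omega}\int_\Omega\frac{|\mathcal E(x')|}{|x-x'|}\,dx'\le C.
\end{equation}

\textbf{Step 3: the estimate of $\gamma_\xi$.} By \eqref{Eb} and Lemma \ref{Green}, the Green potential of $\mathcal E$ is uniformly Lipschitz and tends to zero in $L^1(\Omega)$. Hence it tends to zero in $C^{0,3/4}(\Ob)$.

On $\partial\Omega$ we have $s\ge d$ and
\[
\gamma_\xi=-2\log(1+\mu^2/s^2)+\tau\psi.
\]
By \eqref{psi} and \eqref{par}, these boundary values are $O(d^{3/2})$, and their tangential derivative is $O(d^{1/2})$. So their harmonic extension also tends to zero in $C^{0,3/4}(\Ob)$. This completes the proof of $(a)$.

\textbf{Step 4: conclusion.} Since $\int W|y|\,dy<\infty$, \eqref{E} and \eqref{Eb} give $\|f-f_0-W_\mu\|_{L^1(\Omega)}=O(d)$. As $\mu/d\to0$, this proves $(b)$. Finally,
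\[
u_\xi(\xi)=w(\xi)+o(1)=4\log(2d)-4\log\mu+o(1),
\]
and $(c)$ follows from \eqref{par}.
\end{proof}

\appendix
\section{Technical lemmata}

\begin{lem}[\cite{Su}]\label{Suz}
Let $v\in C^2(\overline{B_s})$ satisfy $-\Delta v\le Ke^v$ with a constant $K>0$, and let $\bar v(s)$ be its mean over $\partial B_s$. Then
\[
1-\frac K{8\pi}\int_{B_s}e^v\,dx\le e^{(\bar v(s)-v(0))/2}.
\]
\end{lem}

\begin{lem}[{\cite[Theorem 1]{BM}}]\label{BMl}
Let $w$ be the Green potential of $f$ in a bounded planar domain $D$. If $\|f\|_{L^1(D)}\le\pi$, then $\int_De^{2|w|}\,dx\le2\pi(\operatorname{diam}D)^2$.
\end{lem}

The next statement is a standard consequence of Lemma \ref{BMl}.

\begin{lem}\label{small}
Let $0\le u\in C(\overline{B_s^+})$ vanish on $\{x_2=0\}$ and solve $-\Delta u=Ve^u$ in $B_s^+$, where $0\le V\le b$. If $\int_{B_s^+}Ve^u\le\pi$ and $\int_{B_s^+}u\le M$, then $u\le C(s,b,M)$ in $B_{s/4}^+$.
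\end{lem}

\begin{proof}
Write $u=h+w$, where $w$ is the Green potential of $Ve^u$ in $B_s^+$. The harmonic function $h$ satisfies $0\le h\le u$ and vanishes on the diameter. By odd reflection and the mean value property, it is bounded in $B_{s/2}^+$. Lemma \ref{BMl} then bounds $Ve^u$ in $L^2(B_{s/2}^+)$. Together with the bound on the mass, this bounds $w$ in $B_{s/4}^+$.
\end{proof}

\begin{lem}\label{Green}
Let $\xi\in\Omega$ and $d=\operatorname{dist}(\xi,\partial\Omega)$. Then
\[
0<G(x,\xi)\le\frac{Cd}{|x-\xi|},\qquad|\nabla_xG(x,\xi)|\le\frac C{|x-\xi|}.
\]
As $d\to0$,
\[
2\pi H(\xi,\xi)=\log(2d)+o(1),\qquad2\pi|\nabla_xH(\xi,\xi)|=\frac{1+o(1)}{2d},\qquad\sup_{B(\xi,d/2)}|D_x^2H(\cdot,\xi)|\le\frac C{d^2}.
\]
\end{lem}

\begin{proof}
The first two bounds are classical. Let $\nu$ be the inner normal at the boundary point nearest to $\xi$. The domain contains a disc, and is contained in the exterior of another disc, both of fixed radius and tangent to $\partial\Omega$ at that point. Comparison with their explicit Green functions gives
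\[
2\pi H(\xi+dy,\xi)-\log d-\log|y+2\nu|\to0
\]
uniformly for $|y|\le3/4$. This difference is harmonic in $y$, so its derivatives also tend to zero on $\overline{B_{1/2}}$.
\end{proof}

\end{document}
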